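\documentclass[12pt, leqno]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Spec}{{\mathrm{Spec}}\,}
\newcommand{\Hom}{{\mathrm{Hom}}}
\newcommand{\End}{{\mathrm{End}}}
\newcommand{\cHom}{{\mathcal{H}om}}
\newcommand{\Ker}{{\mathrm{Ker}}}
\newcommand{\im}{{\mathrm{Im}}}
\newcommand{\Fr}{{\mathrm{Fr}}}
\newcommand{\id}{{\mathrm{id}}}
\newcommand{\pr}{{\mathrm{pr}}}
\newcommand{\dv}{{\mathrm{div}}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\ol}{\overline}
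\newcommand{\wt}{\widetilde}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cW}{{\mathcal W}}

\begin{document}
\title{A note on rational points of hyperbolic surfaces in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A conjecture of Lang predicts that a projective variety over a function field has finitely many rational points if it receives no non-constant map from an abelian variety or from a variety defined over the constants. We show that this fails in every positive characteristic, for a surface with ample canonical bundle, nef and big cotangent bundle and non-zero Kodaira--Spencer class. We prove that its rational points form finitely many orbits of an endomorphism. The same surface carries a Zariski dense non-archimedean entire curve.
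\end{abstract}

\tableofcontents

\section*{Introduction}

A curve of genus at least two over a function field has only finitely many rational points unless it is isotrivial. This was proved by Manin \cite{manin} and Grauert \cite{grauert} in characteristic zero and by Samuel \cite{samuel} in characteristic $p>0$. The exception is a real one even when the field of constants is finite: on a curve defined over a finite field, the Frobenius endomorphism produces infinitely many rational points from any non-constant one.

Lang \cite{lang} conjectured that hyperbolic varieties of any dimension behave in the same way. Hyperbolicity is understood here in the algebraic sense that every morphism from an abelian variety is constant. In characteristic $p$ one must also take inseparable maps into account, as the unirational surfaces of general type of Shioda \cite{shioda} show. The problem of finding the correct form of Lang's conjectures in this setting is discussed by Abramovich and Voloch \cite{av2}, who consider in particular the role of the Kodaira--Spencer class; see also \cite{gasbarri}. If we exclude all images of constant varieties, separable or not, we arrive at the following statement.

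\begin{conj}[Lang's conjecture, form in characteristic $p$]\label{conj}
Let $L$ be a global field of characteristic $p$ and let $X$ be a smooth projective variety over $L$. Assume that $X_{\ol{L}}$ receives no non-constant morphism from an abelian variety and no non-constant rational map from a variety defined over $\ol{\F}_p$. Then $X(L)$ is finite.
\end{conj}

For subvarieties of abelian varieties this follows from the Mordell--Lang theorem of Hrushovski \cite{hrushovski}, which completed work of Abramovich and Voloch \cite{av1}. For varieties with ample cotangent bundle it follows from a theorem of Gillet and R\"ossler \cite{gr}, preceded by results of Noguchi \cite{noguchi} and Martin-Deschamps \cite{md}. In all these theorems, infinite sets of rational points are accounted for by abelian varieties and constant varieties.

In this paper, we disprove Conjecture \ref{conj} for every $p$ (Corollary \ref{cor:1}). We construct a surface $X$ which satisfies its hypotheses and has, moreover, ample canonical bundle, nef and big cotangent bundle and non-zero Kodaira--Spencer class (Theorem \ref{thm:1}). It has a purely inseparable endomorphism $\Phi$, all of whose infinite orbits are Zariski dense. We also prove a finiteness theorem which replaces the conjecture for this surface: the rational points form finitely many $\Phi$-orbits (Theorem \ref{thm:2}). Finally, $X$ has a Zariski dense non-archimedean entire curve (Theorem \ref{thm:3}). So, in characteristic $p$, the expected relation between algebraic and non-archimedean hyperbolicity (see Cherry \cite{cherry1}, \cite{cherry2} and, in characteristic zero, Javanpeykar--Vezzani \cite{jv}) fails already for surfaces. We prove nothing about characteristic zero.

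Let us outline the argument. The surface is a component of a moduli space of shtukas in the sense of Drinfeld \cite{drinfeld} and Lafforgue \cite{lafforgue}, whose pole is a point over $\F_p$ and whose zero is transcendental over $\F_p$. Since the pole is fixed by Frobenius, Drinfeld's partial Frobenius morphism at the pole is an endomorphism. Hilbert modular surfaces over finite fields have similar endomorphisms, but they are constant varieties, and the main task is to show that the transcendental zero removes every trace of constancy. Given a curve in $X$, we descend a subbundle of positive degree along Frobenius until it is no longer horizontal, a device familiar from \cite{samuel} and \cite{szpiro}. This proves hyperbolicity, and shows that certain vector bundles on the curve are simple. For a constant curve, simplicity leads to a contradiction with a parity. The finiteness theorem combines the same descent with the jet argument of \cite{grauert}, \cite{noguchi}.

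\section{Preliminaries and statement of results}

We fix a prime $p$ and write $C$ for the projective line over $\F_p$, with coordinate $t$ on $\A^1 = C \setminus \{\infty\}$. For an $\F_p$-scheme $S$, we write $\Fr$ for its absolute Frobenius and $\sigma$ for the endomorphism $\id \times \Fr$ of $C \times S := C \times_{\F_p} S$. If $\cE$ is a sheaf on $C \times S$ and $x \in C(S)$, then $\cE_x$ is the pullback of $\cE$ along the graph of $x$. With $x^p := x \circ \Fr$, we have
\begin{equation}\label{eq:fiber}
(\sigma^*\cE)_{x^p} = \Fr^*\cE_x.
\end{equation}

Two standard facts will be used repeatedly.
\begin{itemize}
\item[(F1)] Let $S$ be a smooth variety over a perfect field, or its generic point, and let $V$ be a vector bundle on $S$. A subbundle of $\Fr^*V$ is horizontal for the canonical connection if and only if it is the pullback of a subbundle of $V$, which is then unique (Cartier descent, \cite[Theorem 5.1]{katz1}).
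\item[(F2)] On a normal connected variety over a field containing $\F_{p^n}$, vector bundles $V$ with an isomorphism $\Fr^{n*}V \cong V$ are equivalent to \'etale local systems of $\F_{p^n}$-vector spaces (\cite[Proposition 4.1.1]{katz2}, \cite{ls}). In particular, such a $V$ is \emph{\'etale trivial}, that is, trivial on a finite \'etale cover.
\end{itemize}

Let $R$ be a set of four closed points of $\A^1$ and let $D$ be the quaternion algebra over $\F_p(t)$ ramified exactly at $R$. By weak approximation, there is a separable double cover $\pi: \wt{C} \lra C$ of smooth projective curves in which $\infty$ splits and no point of $R$ splits. The function field of $\wt{C}$ embeds in $D$. We fix an embedding, and a sheaf $\cD$ of maximal $\cO_C$-orders in $D$ containing $\pi_*\cO_{\wt{C}}$. Outside $R$, $\cD$ is an Azumaya algebra.

\begin{defn}\label{def:sht}
Let $S$ be an $\F_p$-scheme and $\theta \in (\A^1 \setminus R)(S)$. A shtuka over $S$ with zero $\theta$ is a locally free right $\cD \boxtimes \cO_S$-module $\cE$ of rank one, with a $\cD$-linear isomorphism $\tau: \sigma^*\cE \lra \cE$ defined outside the graphs of $\theta$ and $\infty$, such that the following hold.
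\begin{enumerate}
\item[{\rm (i)}] Near the graph of $\theta$, $\tau$ extends to a morphism whose cokernel is a vector bundle of rank two on this graph.
\item[{\rm (ii)}] Near the graph of $\infty$, $\tau^{-1}$ extends to a morphism whose cokernel is a vector bundle of rank two on this graph.
\end{enumerate}
If $I \subset \A^1 \setminus R$ is a finite subscheme disjoint from $\theta(S)$, a level $I$ structure is a $\cD$-linear isomorphism $\iota: \cD|_I \boxtimes \cO_S \lra \cE|_{I \times S}$ with $\iota = \tau \circ \sigma^*\iota$.
\end{defn}

Let $\cE'$ be the module which equals $\cE$ away from $\infty$ and $\tau(\sigma^*\cE)$ near $\infty$. The diagram $\cE \hookrightarrow \cE' \hookleftarrow \sigma^*\cE$ is a $\cD$-shtuka of rank one with pole $\infty$ and zero $\theta$ in the sense of \cite{lafforgue}, and the two notions are equivalent.

From now on $\theta$ is an indeterminate and $K := \F_p(\theta)$. Let $M$ be the stack over $K$ of shtukas with zero $\theta$ and level $I$ structure, up to the twist $\cE \mapsto \cE(\infty)$. Equivalently, one requires the degree of the rank four bundle $\cE$ on the fibers of $C \times S \lra S$ to lie in $\{0,1,2,3\}$. We need the following result.

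\begin{thm}[Lafforgue, Lau]\label{thm:ll}
For every $I$, possibly empty, $M$ is a smooth and proper Deligne--Mumford stack of pure dimension two over $K$.
\end{thm}

Smoothness is proved in \cite[I.2, I.3]{lafforgue}. Properness is \cite[Theorem A]{lau}. Its hypothesis says in our case that the sum of the local invariants of $D$, taken in $[0,1)$, exceeds $1$, and this sum is $2$.

Since $M$ is of finite type for $I = \emptyset$, we can fix $I$ of such large degree that no shtuka over a field extension of $K$ has a non-zero $\cO$-linear endomorphism vanishing on $I$. Then $M$ is a smooth proper algebraic space of dimension two, and hence a projective scheme \cite[V.4]{knutson}.

For a shtuka $(\cE,\tau)$ and $x \in \{\infty, \theta\}$, put $P_x := (\sigma^*\cE)_x$ and
$$ N_{\infty} := \im(\tau^{-1}: \cE_{\infty} \lra P_{\infty}), \qquad N_{\theta} := \Ker(\tau: P_{\theta} \lra \cE_{\theta}). $$
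These are $\cD$-stable subbundles of rank two. They recover $\cE$ from $\sigma^*\cE$, because
\begin{equation}\label{eq:recover}
\tau^{-1}(\cE) =
\begin{cases}
\Ker(\sigma^*\cE \to P_{\infty}/N_{\infty}) & \text{near $\infty$}, \\
(t-\theta)^{-1}\Ker(\sigma^*\cE \to P_{\theta}/N_{\theta}) & \text{near $\theta$}.
\end{cases}
\end{equation}
In particular,
\begin{equation}\label{eq:coker}
\cE'/\cE \cong P_{\infty}/N_{\infty}, \qquad \cE'/\sigma^*\cE \cong N_{\theta}.
\end{equation}
By Morita equivalence, $T_x := \cHom_{\cD}(N_x, P_x/N_x)$ is a line bundle. Applying this to the universal shtuka, we get line bundles $T_{\infty}, T_{\theta}$ on $M$. We call their duals $\omega_{\infty}, \omega_{\theta}$.

The next proposition is the usual deformation theory of shtukas. Let $\cT$ be the sheaf of all derivations of $\cO_M$. It is a vector bundle of rank three, and the Kodaira--Spencer class of $M$ is the class of the extension $0 \to T_{M/K} \to \cT \to \cO_M \to 0$, whose last map is $v \mapsto v(\theta)$.

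\begin{prop}\label{prop:tangent}
We have $T_{M/K} = T_{\infty} \oplus T_{\theta}$ and $\cT = T_{\infty} \oplus \cT_{\theta}$, where $\cT_{\theta}$ is an extension
\begin{equation}\label{eq:ks}
0 \lra T_{\theta} \lra \cT_{\theta} \lra \cO_M \lra 0.
\end{equation}
If $f: S \lra M$ is a morphism and $\partial$ is a derivation of $\cO_S$, the component of $f_*\partial$ in $f^*T_{\infty}$ vanishes if and only if $N_{\infty} \subset P_{\infty} = \Fr^*\cE_{\infty}$ is stable under the canonical connection along $\partial$.
\end{prop}

\begin{proof}
Let $\cE$ be the shtuka given by $f$. A section of $f^*\cT$ is an extension $\wt{\cE}$ of it to $S[\epsilon]$, where $\epsilon^2=0$, with zero $\theta + c\epsilon$ for some $c \in \Gamma(S,\cO_S)$. The Frobenius of $S[\epsilon]$ kills $\epsilon$, so $\sigma^*\wt{\cE}$ is canonically the constant extension $(\sigma^*\cE)[\epsilon]$. By \eqref{eq:recover}, $\wt{\cE}$ is determined by $c$ and by $\cD$-stable subbundles lifting $N_{\infty}$ and $N_{\theta}$ along the graphs of $\infty$ and $\theta + c\epsilon$. Conversely, any such data define by \eqref{eq:recover} a module lifting $\cE$. Its pullback by $\sigma$ is again $(\sigma^*\cE)[\epsilon]$, so it is a shtuka. The level structure lifts uniquely, by the formula $\iota = \tau \circ \sigma^*\iota$.

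The lifts of $N_x$ form a torsor under $f^*T_x$. For $x = \infty$, and for $x = \theta$ when $c=0$, the constant lift trivializes this torsor. This gives the decompositions. The last assertion holds because the identification $\sigma^*\wt{\cE} = (\sigma^*\cE)[\epsilon]$ is the one which defines the canonical connection.
\end{proof}

Near $\infty$, the map $\tau$ identifies $(\sigma^*\cE, \sigma^*\tau)$ with $(\cE',\tau)$. Hence $(\cE',\tau,\iota)$ is again a shtuka with zero $\theta$ and level $I$ structure, and we obtain a morphism over $K$
$$ \varphi: M \lra M, \qquad (\cE,\tau,\iota) \mapsto (\cE',\tau,\iota). $$
This is one of the two partial Frobenius morphisms of \cite{drinfeld}.

\begin{prop}\label{prop:phi}
{\rm (1)} We have $\varphi^*\omega_{\infty} \cong \omega_{\infty}^{\otimes p}$ and $\varphi^*\omega_{\theta} = \omega_{\theta}$. The differential of $\varphi$ kills $T_{\infty}$ and induces on $T_{\theta}$ the identification $T_{\theta} = \varphi^*T_{\theta}$. \\
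{\rm (2)} The morphism $\varphi$ is finite and bijective on geometric points. It has degree $p$ on each geometric component of $M$.
\end{prop}

\begin{proof}
Passing from $\cE$ to $\cE'$ does not change $N_{\theta} \subset P_{\theta}$, and replaces $N_{\infty} \subset P_{\infty}$ by its Frobenius pullback. Over $S[\epsilon]$, the Frobenius pullback of any lift of $N_{\infty}$ is the constant lift. This proves (1).

The module $\Ker(\sigma^*\cE \to P_{\infty}/N_{\infty})$, with $\sigma^*\tau$ and $\sigma^*\iota$, is a shtuka with zero $\theta^p$, since near $\infty$ it is isomorphic to $(\cE,\tau)$. This defines a morphism $\psi$ from $M$ to its Frobenius twist over $K$. The composite $\psi \circ \varphi$ sends $(\cE,\tau,\iota)$ to its pullback by $\sigma$, so it is the relative Frobenius of $M$. Therefore $\varphi$ is injective on geometric points. It is thus finite and permutes the geometric components, and its degree on each of them divides $p^2$. The degree is neither $1$ nor $p^2$, because $d\varphi$ has rank one.
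\end{proof}

We select a component by means of a point with complex multiplication.

\begin{prop}\label{prop:cm}
There exist $z \in M(\ol{K})$ and $m \geq 1$ such that $\varphi^{2m}(z) = z$ and the differential of $\varphi^{2m}$ at $z$ has eigenvalues $0$ and $\lambda$, where $\lambda$ is transcendental over $\F_p$.
\end{prop}

\begin{proof}
Let $\infty_1, \infty_2 \in \wt{C}(\F_p)$ and $\theta_1, \theta_2 \in \wt{C}(\ol{K})$ be the points over $\infty$ and $\theta$. The Lang isogeny of the Jacobian of $\wt{C}$ is surjective, so there is a line bundle $\cL$ on $\wt{C}_{\ol{K}}$ with $\sigma^*\cL \cong \cL(\infty_1 - \theta_1)$. As $\cD$ is locally free of rank two over $\pi_*\cO_{\wt{C}}$, the module $\cE := \pi_*\cL \otimes_{\pi_*\cO_{\wt{C}}} \cD$ is a shtuka over $\ol{K}$. It has a level $I$ structure by Lang's theorem. Let $z$ be the resulting point.

The point $\varphi^n(z)$ is obtained by replacing $\cL$ by $\cL(n\infty_1)$. The divisor class of $\infty_1 - \infty_2$ is torsion, so there is $\gamma \in \F_p(\wt{C})^{\times}$ with divisor $m(\infty_1 - \infty_2)$ for some $m \geq 1$. Replacing $\gamma$ by a power, we may assume $\gamma = 1$ on $\pi^{-1}(I)$. Multiplication by $\gamma$ is an isomorphism from $\cL(2m\infty_1)$ to $\cL(m\pi^*\infty)$ which respects $\tau$ and the level structure. Hence $\varphi^{2m}(z) = z$.

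The space $P_{\theta}$ is the direct sum of two parts on which $\gamma$ acts by $\gamma(\theta_1)$ and $\gamma(\theta_2)$, and $N_{\theta}$ is the first of them. By Proposition \ref{prop:phi}(1), the eigenvalues are $0$ and $\lambda = \gamma(\theta_2)/\gamma(\theta_1)$. This is the value at the generic point $\theta_1$ of a function with divisor $2m(\infty_2 - \infty_1)$, so it is transcendental.
\end{proof}

Let $X$ be the geometric component of $M$ containing $z$ and put $\Phi := \varphi^{2m}|_X$. We regard $X$ and $\Phi$ as defined over a finite separable extension $L_0 \subset \ol{K}$ of $K$. Thus $X$ is a smooth projective geometrically connected surface and $\Phi$ is a purely inseparable endomorphism of degree $p^{2m}$. Our first theorem concerns the geometry of $X$.

\begin{thm}\label{thm:1}
Let $\Omega$ be an algebraically closed field containing $\ol{K}$. \\
{\rm (1)} The canonical bundle of $X$ is ample. The cotangent bundle of $X$ is a direct sum of two nef line bundles, and it is big. \\
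{\rm (2)} Every morphism from an abelian variety over $\Omega$ to $X_{\Omega}$ is constant. In particular, $X_{\Omega}$ contains no curve of geometric genus $0$ or $1$. \\
{\rm (3)} Let $k \subset \Omega$ be an algebraically closed subfield with $\theta \notin k$ and let $Z$ be an irreducible variety over $k$. Then every rational map from $Z_{\Omega}$ to $X_{\Omega}$ is constant. \\
{\rm (4)} The Kodaira--Spencer class of $X$ is non-zero over every finite separable extension of $L_0$.
\end{thm}

The second theorem describes the rational points. By an orbit we mean a set $\{\Phi^n(x)\}_{n \geq 0}$.

\begin{thm}\label{thm:2}
{\rm (1)} Every infinite orbit in $X(\ol{K})$ is Zariski dense. \\
{\rm (2)} There is a finite separable extension $L$ of $L_0$ such that $X(L)$ contains an infinite orbit. \\
{\rm (3)} For every finite separable extension $L$ of $L_0$, the set $X(L)$ is a finite union of orbits.
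\end{thm}

\begin{cor}\label{cor:1}
Conjecture \ref{conj} is false for every $p$. It remains false if one assumes in addition that the canonical bundle is ample, the cotangent bundle is nef and big and the Kodaira--Spencer class is non-zero, and asks only that $X(L)$ not be Zariski dense.
\end{cor}

\begin{proof}
Apply Theorem \ref{thm:1} with $\Omega = \ol{K}$ and $k = \ol{\F}_p$, and take $L$ as in Theorem \ref{thm:2}(2).
\end{proof}

By \cite{samuel} there is no such example in dimension one, and by \cite{gr} there is none with ample cotangent bundle. Since $k$ is arbitrary in Theorem \ref{thm:1}(3), extension of constants gives a surface with the same properties over a finite extension of $k(\theta)$, for any algebraically closed field $k$ of characteristic $p$.

The third theorem is the analytic counterpart of Theorem \ref{thm:2}(1),(2).

\begin{thm}\label{thm:3}
Let $\Omega$ be an algebraically closed field of characteristic $p$ which is complete for a non-trivial absolute value. Then there are an embedding $\ol{K} \hookrightarrow \Omega$ and an analytic map $\A^{1,{\rm an}}_{\Omega} \lra X_{\Omega}^{\rm an}$ with Zariski dense image.
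\end{thm}

\section{Proofs}

Let $\Omega$ be an algebraically closed field containing $\ol{K}$. The letter $Y$ always stands for a smooth projective connected curve over $\Omega$, so that $C \times Y = \PP^1_{\Omega} \times_{\Omega} Y$. For a coherent sheaf $\cG$ on $C \times Y$ we put
$$ \delta(\cG) := -\deg R\pr_{Y*}\cG. $$
This is additive in exact sequences, and $\delta(\sigma^*\cG) = p\,\delta(\cG)$ by flat base change. Numerical classes of line bundles are written additively.

All our inequalities come from the following lemma. Its proof uses the map to a Grassmannian which also serves to show that moduli spaces of shtukas are quasi-projective.

\begin{lem}\label{lem:pos}
Let $\cG$ be a vector bundle on $C \times Y$ such that $\cG_x$ is \'etale trivial for infinitely many $x \in C(\Omega)$. Then $\delta(\cG) \geq 0$. If equality holds, then $\cG$ is a pullback from $\PP^1_{\Omega}$ after $Y$ is replaced by a finite \'etale cover.
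\end{lem}

\begin{proof}
We have $\deg \cG_x = 0$ for all $x$, so $\delta(\cG(a\infty))$ is independent of $a$. Choose $a$ so that the restrictions of $\cG(a\infty)$ to the fibers of $\pr_Y$ are globally generated. Then $H := \pr_{Y*}\cG(a\infty)$ is a vector bundle of degree $-\delta(\cG)$, and its formation commutes with base change. Take distinct points $x_1, \dots, x_n \in \A^1(\Omega)$ with $\cG_{x_i}$ \'etale trivial. For $n$ large, the evaluation map $H \lra \bigoplus_i \cG_{x_i}$ is injective on every fiber. After a finite \'etale cover, $H$ is therefore a subbundle of a trivial bundle. Hence $\deg H \leq 0$, with equality only if $H$ is trivial.

In the latter case $\cG(a\infty)$ is a quotient of a trivial bundle. The corresponding morphism from $\PP^1_{\Omega} \times Y$ to a Grassmannian has degree zero on each $\{x\} \times Y$, so it factors through $\PP^1_{\Omega}$.
\end{proof}

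Let $(\cE,\tau)$ be a shtuka with zero $\theta$ over a smooth $\Omega$-variety and let $x \in \A^1(\F_{p^n})$. No conjugate of $x$ equals $\theta$, so $\tau$ and \eqref{eq:fiber} give an isomorphism $\Fr^{n*}\cE_x \cong \cE_x$. By (F2), $\cE_x$ is \'etale trivial. Thus Lemma \ref{lem:pos} applies to the shtuka $\cE$ attached to any morphism $f: Y \lra M_{\Omega}$. For such an $f$ we put
$$ d_{\infty} := \deg f^*\omega_{\infty}, \qquad d_{\theta} := \deg f^*\omega_{\theta}. $$
For $x \in \{\infty,\theta\}$, Morita equivalence gives $P_x = W^{\oplus 2}$ and $N_x = \ell^{\oplus 2}$, where $\ell$ is a line subbundle of a bundle $W$ of rank two and degree zero. Hence $d_x = 2\deg \ell = \deg N_x$. Computing $\delta(\cE')$ in two ways by \eqref{eq:coker}, we find $\delta(\cE) + d_{\infty} = p\,\delta(\cE) - d_{\theta}$, that is,
\begin{equation}\label{eq:delta}
(p-1)\,\delta(\cE) = d_{\infty} + d_{\theta}.
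\end{equation}

\begin{prop}\label{prop:ample}
The canonical class $K_M = \omega_{\infty} + \omega_{\theta}$ is ample, and $\omega_{\infty}, \omega_{\theta}$ are nef. On $X$ we have $\omega_{\infty}^2 = \omega_{\theta}^2 = 0$ and $\omega_{\infty} \cdot \omega_{\theta} > 0$.
\end{prop}

\begin{proof}
Suppose that $\delta(\cE) = 0$ for some $f: Y \lra M_{\Omega}$. After an \'etale cover, $\cE$ is a pullback from $\PP^1_{\Omega}$. Since $H^0(Y,\cO_Y) = \Omega$, so are the action of $\cD$, the map $\tau$ and the level structure. Hence $f$ is constant.

Now form the bundle $H$ of the proof of Lemma \ref{lem:pos} for the universal shtuka on $M_{\Omega}$. By the same argument, $\det H^{-1}$ is globally generated on a finite \'etale cover of $M_{\Omega}$. We have just seen that it has positive degree on every curve, so it is ample. By \eqref{eq:delta}, $K_M$ is numerically equivalent to $(p-1)\det H^{-1}$, and so it is ample too.

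By Proposition \ref{prop:phi}, $\varphi^{n*}K_M = p^n\omega_{\infty} + \omega_{\theta}$ and $\varphi^{n*}(\omega_{\infty} + p^n\omega_{\theta}) = p^nK_M$. As $\varphi$ is finite and surjective, both $p^n\omega_{\infty} + \omega_{\theta}$ and $\omega_{\infty} + p^n\omega_{\theta}$ are ample for all $n$. This gives nefness. Finally, $\Phi^*$ multiplies intersection numbers on $X$ by $p^{2m}$, while it multiplies $\omega_{\infty}^2$ by $p^{4m}$ and fixes $\omega_{\theta}^2$. So these two numbers vanish, and $2\,\omega_{\infty} \cdot \omega_{\theta} = K_X^2 > 0$.
\end{proof}

We turn to descent along Frobenius.

\begin{lem}\label{lem:descent}
Let $S$ be a smooth variety over $\Omega$ or the spectrum of a finite extension of $K$, and let $f: S \lra M$ be a morphism over $K$. If $N_{\infty} \subset \Fr^*\cE_{\infty}$ is horizontal, then $f = \varphi \circ f^{\flat}$ for some $f^{\flat}: S \lra M$.
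\end{lem}

\begin{proof}
By (F1), $N_{\infty} = \Fr^*N^{\flat}$ for a $\cD$-stable subbundle $N^{\flat} \subset \cE_{\infty}$ of rank two. Put $\cE^{\flat} := \Ker(\cE \to \cE_{\infty}/N^{\flat})$. By \eqref{eq:recover}, $\sigma^*\cE^{\flat} = \tau^{-1}(\cE)$ near $\infty$. So $\tau^{-1}$ maps $\cE^{\flat}$ into $\sigma^*\cE^{\flat}$ there, with cokernel $\cE_{\infty}/N^{\flat}$. Thus $(\cE^{\flat},\tau,\iota)$ is a shtuka, and $\varphi$ sends it to $(\cE,\tau,\iota)$.
\end{proof}

\begin{prop}\label{prop:nonhor}
Let $Z$ be a smooth projective connected variety over $\Omega$, and compute degrees on a fixed smooth complete intersection curve of very ample divisors. Let $f: Z \lra M_{\Omega}$ be non-constant, with shtuka $\cE$. Then there are a shtuka $\cE^{\flat}$ over $Z$ which agrees with $\cE$ away from $\infty$, a point $x \in (C \setminus R)(\Omega)$, and a $\cD$-stable subbundle $N \subset \Fr^*\cE^{\flat}_x$ of rank two and positive degree which is not horizontal.
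\end{prop}

\begin{proof}
Since $K_M$ is ample, $f^*K_M$ has positive degree. So $N_{\infty}$ or $N_{\theta}$ has positive degree.

In the first case take $x = \infty$. As long as $N_{\infty}$ is horizontal, we replace $f$ by the morphism $f^{\flat}$ of Lemma \ref{lem:descent}. Each step divides the positive integer $\deg N_{\infty}$ by $p$, so the process stops.

In the second case take $\cE^{\flat} = \cE$ and put $x_n := \theta^{1/p^n}$. For $n \geq 1$ we have $x_n \neq \theta$, so $\tau$ identifies $\cE_{x_n}$ with $\Fr^*\cE_{x_{n+1}}$. If $N_{\theta} \subset \Fr^*\cE_{x_1}$ is horizontal, it is the pullback of a $\cD$-stable subbundle of $\cE_{x_1} = \Fr^*\cE_{x_2}$. We continue in this way. Again each step divides the degree by $p$, so we reach a subbundle which is not horizontal.
\end{proof}

\begin{cor}\label{cor:simple}
Let $Z$, $f$ and $\cE$ be as in Proposition \ref{prop:nonhor}. \\
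{\rm (1)} There is a non-zero map from a line bundle of positive degree to $\Omega^1_{Z}$. \\
{\rm (2)} If $Z$ is a curve, then $\End_{\cD}(\cE_y) = \Omega$ for all but finitely many $y \in C(\Omega)$.
\end{cor}

\begin{proof}
The fiber of $\cD$ at $x^p$ is a matrix algebra over $\Omega$, and it acts horizontally on $\Fr^*\cE^{\flat}_x$. So we can write $\Fr^*\cE^{\flat}_x = W^{\oplus 2}$ and $N = \ell^{\oplus 2}$. Here $W$ is a bundle with connection of rank two and degree zero, and $\ell \subset W$ is a line subbundle of positive degree which is not horizontal. Its second fundamental form is a non-zero map $\ell \otimes (W/\ell)^{-1} \lra \Omega^1_Z$, which proves (1).

Let $u \in \End_{\cD}(\cE^{\flat}_x)$. Then $\Fr^*u$ corresponds to a horizontal endomorphism $v$ of $W$. As $\deg \ell > \deg W/\ell$, it preserves $\ell$ and acts on it by some $c \in \Omega$. The kernel of $v-c$ is a horizontal saturated subsheaf containing $\ell$, so it is $W$. Hence $u$ is a scalar. Now (2) follows from the semicontinuity theorem, since $\cE^{\flat}$ and $\cE$ agree away from $\infty$.
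\end{proof}

The next proposition is the heart of Theorem \ref{thm:1}.

\begin{prop}\label{prop:const}
Let $k \subset \Omega$ be an algebraically closed subfield with $\theta \notin k$, and assume that $Y = Y_0 \otimes_k \Omega$ for a curve $Y_0$ over $k$. Then every morphism $f: Y \lra M_{\Omega}$ is constant.
\end{prop}

\begin{proof}
Assume that $f$ is not constant and let $(\cE,\tau)$ be its shtuka. There is a smooth $k$-subalgebra $A \subset \Omega$ containing $\theta$ such that $(\cE,\tau)$ comes from a shtuka over $Y_0 \times_k S$ with zero $\theta$, where $S := \Spec A$. Choose $s_0 \in S(k)$ and put $\theta_0 := \theta(s_0) \in k$. Let $(\cE^0,\tau_0)$ be the fiber at $s_0$, with scalars extended to $\Omega$. It is a shtuka over $Y$ with zero $\theta_0$.

We claim that $\cE_x \cong \cE^0_x$ as $\cD$-modules for every $x \in (\A^1 \setminus R)(\ol{\F}_p)$ which is not conjugate to $\theta_0$. Let $\F_p(x) = \F_{p^n}$, and let $S' \subset S$ be the open subset where $\theta$ differs from all conjugates of $x$. It is connected and contains $s_0$. Over $Y_0 \times_k S'$, the fiber at $x$ of our family is $\cD$-linearly isomorphic to its pullback by $\Fr^n$. By (F2), it comes from an \'etale local system with an action of $\cD$. Since $Y_0$ is proper, $\pi_1(Y_0 \times_k S') = \pi_1(Y_0) \times \pi_1(S')$ by \cite[X.1.7]{sga1}. So the pullbacks of this local system to $Y$ along any two $\Omega$-points of $S'$ are isomorphic. The claim follows.

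Let $\cH$ be the direct image of $\cHom_{\cD}(\cE^0,\cE)$ on $\PP^1_{\Omega}$. On a dense open set it is locally free with fibers $\Hom_{\cD}(\cE^0_x,\cE_x)$. By the claim and Corollary \ref{cor:simple}(2), for some $x$ in this set the fiber is a line spanned by an isomorphism. Hence $\cH$ has rank one, and it has a rational section $u$ which is an isomorphism from $\cE^0$ to $\cE$ over $U \times Y$ for a dense open $U \subset \PP^1_{\Omega}$. The map $\tau \circ \sigma^*u \circ \tau_0^{-1}$ is another rational section of $\cH$, so
$$ \tau \circ \sigma^*u \circ \tau_0^{-1} = c\,u \qquad \text{for some } c \in \Omega(t)^{\times}. $$

We take determinants of these maps of rank four bundles. The divisor of $\det u$ is the pullback of a divisor $\sum_a n_a[a]$ on $\PP^1_{\Omega}$, and that of $\det \sigma^*u$ is the pullback of $\sum_a n_a[a^p]$. The divisors of $\det \tau$ and $\det \tau_0$ come from $2[\theta] - 2[\infty]$ and $2[\theta_0] - 2[\infty]$. Therefore
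$$ 2[\theta] - 2[\theta_0] + \sum_a n_a([a^p] - [a]) = 4\,\dv(c). $$
Add up the coefficients at the points $\theta^{p^j}$, $j \in \Z$. The sum over $a$ contributes zero, and $\theta_0$ is not among these points because $\theta \notin k$. We conclude that $2$ is divisible by $4$, which is absurd.
\end{proof}

One more inequality controls the Kodaira--Spencer class. It will also be used for Theorem \ref{thm:2}(3).

\begin{prop}\label{prop:split}
Let $f: Y \lra M_{\Omega}$ be a morphism such that the pullback of \eqref{eq:ks} to $Y$ splits. Then $d_{\infty} \geq d_{\theta}$.
\end{prop}

\begin{proof}
A splitting gives an extension of the shtuka $\cE$ to $Y[\epsilon]$ with zero $\theta + \epsilon$. The graph of $\theta + \epsilon$ projects isomorphically onto the subscheme $\{(t-\theta)^2 = 0\}$ of $C \times Y$. By the proof of Proposition \ref{prop:tangent}, we obtain a quotient $Q$ of $\sigma^*\cE$ which is locally free of rank two on this subscheme and lifts $P_{\theta}/N_{\theta}$. It is an extension of $P_{\theta}/N_{\theta}$ by itself, so $\delta(Q) = 2d_{\theta}$.

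Let $0 \leq j < n$. The sheaf $\sigma^{j*}Q$ is a quotient of $\sigma^{(j+1)*}\cE$ supported over $\theta^{p^j}$. Near this point the maps $\sigma^{i*}\tau$ with $i > j$ are isomorphisms, so they identify $\sigma^{n*}\cE$ with $\sigma^{(j+1)*}\cE$. The points $\theta^{p^j}$ are distinct, and we get a surjection
$$ \sigma^{n*}\cE \lra \bigoplus_{0 \leq j < n} \sigma^{j*}Q. $$
Its kernel $\cG$ is a vector bundle, because the target has projective dimension one. It agrees with $\sigma^{n*}\cE$ over $\A^1(\ol{\F}_p)$, so Lemma \ref{lem:pos} gives
$$ 0 \leq \delta(\cG) = p^n\delta(\cE) - 2d_{\theta}\,\frac{p^n-1}{p-1}. $$
Letting $n \to \infty$ we get $(p-1)\delta(\cE) \geq 2d_{\theta}$, and we conclude by \eqref{eq:delta}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}]
(1) By Propositions \ref{prop:tangent} and \ref{prop:ample}, only bigness remains to be checked. The tautological class on $\PP(\omega_{\infty} \oplus \omega_{\theta})$ is nef, and its cube is $\omega_{\infty}^2 + \omega_{\infty} \cdot \omega_{\theta} + \omega_{\theta}^2 > 0$.

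(2) The cotangent bundle of an abelian variety is trivial, so the first assertion follows from Corollary \ref{cor:simple}(1). A curve of geometric genus at most one is the image of an elliptic curve.

(3) The set $Z(k)$ is dense in $Z_{\Omega}$. So a non-constant rational map is defined, and takes different values, at two points of $Z(k)$. Join them by an irreducible curve over $k$ and let $Y_0$ be its smooth projective model. We get a non-constant morphism $Y_0 \otimes_k \Omega \lra X_{\Omega}$, contrary to Proposition \ref{prop:const}.

(4) If the class vanished, \eqref{eq:ks} would split on $X_{\Omega}$. Then $\omega_{\infty} - \omega_{\theta}$ would be nef by Proposition \ref{prop:split}. But its intersection with the nef class $\omega_{\infty}$ is negative by Proposition \ref{prop:ample}.
\end{proof}

Theorem \ref{thm:1} has the following consequence for the dynamics of $\Phi$.

\begin{lem}\label{lem:inv}
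Let $B \subsetneq X_{\Omega}$ be a closed subset with $\Phi(B) \subset B$. Then some positive power of $\Phi$ fixes every point of $B(\Omega)$.
\end{lem}

\begin{proof}
Being injective, $\Phi$ permutes the one-dimensional components of $B$, and hence also its isolated points. So we may assume that $B$ is an irreducible curve stable under some $\Phi^n$ with $n \geq 1$. Let $g$ be the induced endomorphism of the normalization $Y$ of $B$. It is purely inseparable, and $Y$ has genus at least two by Theorem \ref{thm:1}(2). If $\deg g = p^e > 1$, then $Y$ is isomorphic to its $e$-th Frobenius twist. Its point in the coarse moduli space of curves is then defined over a finite field, so $Y$ is defined over $\ol{\F}_p$. This contradicts Theorem \ref{thm:1}(3). Thus $g$ is an automorphism, and so it has finite order.
\end{proof}

Let $\cV$ be the dual of $\cT_{\theta}$. Then $\Omega^1_{M/\F_p} = \omega_{\infty} \oplus \cV$, and $\cV$ is an extension of $\omega_{\theta}$ by $\cO_M\,d\theta$. Let $\PP(\cV)$ be the bundle of its rank one quotients. The next proposition takes the place of ampleness of the cotangent bundle.

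\begin{prop}\label{prop:jet}
The class $\xi := \cO(1) + \omega_{\infty}$ is ample on $\PP(\cV)$.
\end{prop}

\begin{proof}
We work over $\Omega$. The bundle $\cV$ is an extension of nef line bundles, so $\cO(1)$ and $\xi$ are nef. The section $d\theta$ of $\cO(1)$ cuts out the divisor $\Delta := \PP(\omega_{\theta}) \cong M$, and $\xi|_{\Delta} = K_M$ is ample. By the Nakai--Moishezon criterion, it suffices to show that $\xi^d \cdot V > 0$ for each irreducible closed subvariety $V$ of dimension $d > 0$.

This is clear if $V \subset \Delta$. If $V$ meets $\Delta$ without being contained in it, then $\xi^d \cdot V \geq \xi^{d-1} \cdot \Delta \cdot V > 0$. Suppose that $V \cap \Delta = \emptyset$. The complement of $\Delta$ is the affine bundle of splittings of \eqref{eq:ks}. So $V$ is finite over $M$, and $\omega_{\infty} - \omega_{\theta}$ is nef on $V$ by Proposition \ref{prop:split}. Hence $2\xi|_V = (K_M + \omega_{\infty} - \omega_{\theta})|_V$ is ample.
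\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2}]
(1) Apply Lemma \ref{lem:inv} to the closure of the orbit.

(2) Let $L^s$ be the separable closure of $L_0$. As $\Phi$ is injective, a point of $X(L^s)$ with finite orbit is periodic, and so it lies in $\Phi(X(L^s))$. It is therefore enough to find a point of $X(L^s)$ outside $\Phi(X(L^s))$.

The extension $\Phi^*L_0(X) \subset L_0(X)$ is purely inseparable and non-trivial. So there are $g, h \in L_0(X)$ with $\Phi^*h = g^p$ and $g \notin \Phi^*L_0(X)$. The function $h$ is not a $p$-th power in $\ol{K}(X)$, since otherwise $g$ would lie in $\Phi^*\ol{K}(X) \cap L_0(X) = \Phi^*L_0(X)$. Hence $h$ defines a smooth morphism from a dense open subset of $X$ to the affine line. Its image contains an element $a$ of the infinite set $L_0 \setminus L_0^p$, and the smooth fiber over $a$ has an $L^s$-point $x$. If $x = \Phi(x')$ with $x' \in X(L^s)$, then $g$ is regular at $x'$ by normality and $a = g(x')^p$. This is impossible, because $a$ is not a $p$-th power in $L^s$.

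(3) Let $\Gamma$ be the smooth projective curve over $\F_p$ with function field $L$. For a line bundle $\cA$ on a projective $L$-scheme, let $h_{\cA}$ be a Weil height on $L$-points. Up to a bounded function, it is the degree on sections over $\Gamma$ of any extension of $\cA$ to a projective model. We write $h_{\infty}$ for $h_{\omega_{\infty}}$.

We first recall the usual tautological inequality. Let $\cW$ be one of the summands $\omega_{\infty}, \cV$ of $\Omega^1_{M/\F_p}$. If $x \in M(L)$ and the map $x^*\cW \lra \Omega^1_{L/\F_p}$ is non-zero, it defines a point $\wt{x} \in \PP(\cW)(L)$ over $x$. We claim that
\begin{equation}\label{eq:taut}
h_{\cO(1)}(\wt{x}) \leq c_0
\end{equation}
with $c_0$ independent of $x$. Choose a projective model $\cM \lra \Gamma$ of $M_L$. Since $L/K$ is separable, $\cW$ extends to a coherent subsheaf $\ol{\cW} \subset \Omega^1_{\cM/\F_p}$. Let $s$ be the section of $\cM$ which extends $x$. The image of $s^*\ol{\cW} \lra \Omega^1_{\Gamma}$ is a line bundle of degree at most $\deg \Omega^1_{\Gamma}$. It is the pullback of $\cO(1)$ under a section of $\PP(\ol{\cW})$ extending $\wt{x}$. This proves \eqref{eq:taut}.

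For $\cW = \cV$ the map is always non-zero, because $d\theta \neq 0$ in $\Omega^1_{L/\F_p}$. So $h_{\xi}(\wt{x}) \leq h_{\infty}(x) + O(1)$. By Proposition \ref{prop:jet} and the Northcott property of the global field $L$,
\begin{equation}\label{eq:north}
\{x \in M(L) \,|\, h_{\infty}(x) \leq c\} \text{ is finite for every } c.
\end{equation}

For $\cW = \omega_{\infty}$, the inequality shows that $x^*\omega_{\infty} \lra \Omega^1_{L/\F_p}$ is zero as soon as $h_{\infty}(x) > c_0$. By Proposition \ref{prop:tangent}, $N_{\infty}$ is then horizontal. So $x = \varphi(x')$ with $x' \in M(L)$ by Lemma \ref{lem:descent}. We have $h_{\infty}(x) = p\,h_{\infty}(x') + O(1)$, and hence $h_{\infty}(x') \leq h_{\infty}(x) - 1$ if $h_{\infty}(x)$ exceeds a suitable constant $c_1 \geq c_0$. It follows that $M(L) = \bigcup_{n \geq 0} \varphi^n(\Sigma)$, where $\Sigma$ is the finite set \eqref{eq:north} for $c = c_1$. Since $\varphi$ permutes the geometric components, $X(L)$ is the union of the $\Phi$-orbits of those points $\varphi^i(y)$, with $y \in \Sigma$ and $0 \leq i < 2m$, which lie on $X$.
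\end{proof}

\begin{rem}
Along an orbit we have $h_{\infty}(\Phi^n(x)) = p^{2mn}\hat{h} + O(1)$ for a constant $\hat{h}$, and $h_{\omega_{\theta}}(\Phi^n(x)) = O(n)$. If the orbit is infinite, then $\hat{h} > 0$ by \eqref{eq:north}. Two orbits are disjoint or nested, as $\Phi$ is injective. So, for $L$ as in Theorem \ref{thm:2}(2), the number of $x \in X(L)$ with $h_{K_X}(x) \leq T$ is $c \log T + O(1)$ for some $c > 0$.
\end{rem}

The entire curve is obtained by Poincar\'e's classical construction at the fixed point $z$.

\begin{proof}[Proof of Theorem \ref{thm:3}]
By Proposition \ref{prop:cm}, $\ol{K}$ is an algebraic closure of $\F_p(\lambda)$. An element of $\Omega$ of absolute value greater than $1$ is transcendental over $\F_p$. So we can embed $\ol{K}$ in $\Omega$ in such a way that $|\lambda| > 1$.

In suitable analytic coordinates $w$ at $z$ we have $\Phi(w) = Aw + G(w)$, where $A = {\rm diag}(\lambda,0)$ and $G$ has order at least two. After rescaling, the coordinates are valid on the open unit polydisc and the coefficients of $G$ have absolute value at most $1$. We look for a series $e(s) = \sum_{n \geq 1} e_ns^n$ with $e_1 = (1,0)$ and
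\begin{equation}\label{eq:poincare}
e(\lambda s) = \Phi(e(s)).
\end{equation}
For $n \geq 2$, this says that $(\lambda^n - A)e_n$ is the coefficient of $s^n$ in $G(e(s))$, which involves only $e_1, \dots, e_{n-1}$. The inverse of $\lambda^n - A$ has norm $|\lambda|^{-n} < 1$. So there is a unique solution, and $|e_n| \leq 1$ for all $n$ by induction. Thus $e$ converges for $|s| < 1$. By \eqref{eq:poincare}, the maps $s \mapsto \Phi^n(e(\lambda^{-n}s))$ on the discs $|s| < |\lambda|^n$ glue to an analytic map $e: \A^{1,{\rm an}}_{\Omega} \lra X_{\Omega}^{\rm an}$, which still satisfies \eqref{eq:poincare}.

The Zariski closure of its image is stable under $\Phi$. If it were not $X_{\Omega}$, Lemma \ref{lem:inv} would give $e(\lambda^ns) = e(s)$ for some $n \geq 1$. Comparing linear terms, we would get $\lambda^n = 1$, which contradicts $|\lambda| > 1$.
\end{proof}

\end{document}
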